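\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathscr{C}}
\newcommand{\Embed}{\textsc{Embed}}
\newcommand{\poly}{\mathrm{poly}}

\title{Faster Embedding of Graphs into\\ Two-Dimensional Simplicial Complexes and Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decide whether a graph of size $n$ embeds into a two-dimensional simplicial complex with $c$ simplices in time $2^{O(c)}n+2^{O(c\log c)}$. The best previous bounds were $2^{\poly(c)}n^2$, and $f(c)\,n$ for an unspecified function $f$.

In two central cases the additive term disappears. We embed a graph on a surface of Euler genus $g$ in time $2^{O(g)}n$, and we decide whether its crossing number is at most $k$ in time $2^{O(k)}n$, improving on $2^{O(k\log k)}n$.

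All three bounds come from one reduction, which replaces the graph with $2^{O(c)}$ annotated graphs of size $O(c)$ in time $2^{O(c)}n$.
\end{abstract}

\section{Introduction}

\paragraph{Embedding graphs into 2-complexes.}
Planarity testing, the genus problem and the crossing number problem all ask whether a graph fits into some two-dimensional space. Colin de Verdi\`ere, Magnard and Mohar~\cite{CMM} introduced the following common generalization, where a \emph{2-complex} is a finite simplicial complex of dimension at most two.

\medskip\noindent
\Embed$(n,c)$:\\
\textsc{Input}: A graph $G$ of size $n$ (vertices plus edges) and a 2-complex $\C$ with $c$ simplices.\\
\textsc{Question}: Is there a continuous injective map from $G$ to $\C$?
\medskip

They proved that the problem is NP-complete and solved it in time $f(c)\,n^{O(c)}$. Colin de Verdi\`ere and Magnard~\cite{CM} lowered this to $2^{\poly(c)}n^2$, with a polynomial of degree $18+\varepsilon$, and to $(c+w)^{O(c+w)}n$ for graphs of branchwidth $w$. Using~\cite{GKST,Mohar}, they also obtained the bound $f(c)\,n$ for an unspecified $f$. Colin de Verdi\`ere and Hlin\v{e}n\'y~\cite{CH} reduced many variants of the crossing number to \Embed.

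More is known for particular complexes. For a surface of Euler genus $g$, Mohar~\cite{Mohar} gave an algorithm that is linear for fixed $g$. Kawarabayashi, Mohar and Reed~\cite{KMR} announced a simpler one, whose dependence on $g$ has been described as singly exponential; their extended abstract lacks some details and, to our knowledge, has no full version (see~\cite{CM,KP}). Kociumaka and Pilipczuk~\cite{KP} obtained $(g+w)^{O(g+w)}n$ for treewidth $w$. We know of no complete proof of a bound $2^{O(g)}n^{O(1)}$. For crossing number at most $k$, the best bound is $2^{O(k\log k)}n$, due to Lokshtanov, Panolan, Saurabh, Sharma, Xue and Zehavi~\cite{LPSSXZ}.

\paragraph{Our results.}
All our algorithms are deterministic. Parameters are taken to be at least one inside $O(\cdot)$.

\begin{theorem}\label{T:main}
\Embed$(n,c)$ can be solved in time $2^{O(c)}n+2^{O(c\log c)}$.
\end{theorem}

\begin{theorem}\label{T:surf}
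Given a graph $G$ of size $n$ and a surface of Euler genus $g$, orientable or not, one can decide whether $G$ embeds on that surface, and compute an embedding if so, in time $2^{O(g)}n$.
\end{theorem}

\begin{theorem}\label{T:cross}
One can decide whether a graph of size $n$ has crossing number at most $k$ in time $2^{O(k)}n$.
\end{theorem}

\paragraph{Why is a single-exponential bound difficult?}
Like~\cite{CM,KMR,KP,LPSSXZ}, we first reduce the treewidth and then use dynamic programming. In their usual form, both steps lose too much.

The irrelevant vertex method deletes a vertex once it is surrounded by about $c$ nested cycles, which can leave treewidth of order $c^2$. We instead split the graph into $O(c)$ flat parts and guess how many cycles each part needs. These numbers add up to $O(c)$, and so does the treewidth.

Next, a table of partial embeddings records cyclic orders on a separator, so it can have $c^{\Theta(c)}$ entries even when the treewidth is $O(c)$. Our tables contain small topological minors of the graph, in which no cyclic order is chosen at vertices of large degree. If these minors follow a fixed depth-first search tree, there are only $2^{O(c)}$ of them.

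\paragraph{Can the additive term be removed?}
The natural goal is time $2^{O(c)}n$ for every complex, and we do not reach it. The term $2^{O(c\log c)}$ is spent only on instances of size $O(c)$. Proposition~\ref{P:barrier} shows that lowering it to $2^{o(c\log c)}$ would beat exhaustive search for homomorphisms from cubic graphs, which we do not know how to do.

\paragraph{Strategy of the proof and organization of the paper.}
Section~\ref{S:prelim} introduces \emph{sketches}, which are graphs with local constraints on their embedding. Section~\ref{S:flat} finds the flat parts, given an embedding of a contraction of $G$. Section~\ref{S:width} reduces the problem to sketches of width $O(c)$, and Section~\ref{S:size} to sketches of size $O(c)$. Section~\ref{S:small} solves these small instances. The theorems are proved in Section~\ref{S:proofs}, and Section~\ref{S:barrier} concerns the additive term.

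Several ideas are borrowed. Linear time comes from contracting a matching, as in Bodlaender~\cite{Bod} and Jansen, Lokshtanov and Saurabh~\cite{JLS}; the latter paper also reaches treewidth linear in the parameter, for vertex planarization. Section~\ref{S:flat} uses layers as in Baker~\cite{Baker}, decompositions into shortest paths as in~\cite{DMW,Epp00}, and grid minors rooted in a vertex set as in~\cite{TW}. Bounding table sizes by counting planar objects goes back to~\cite{DPBF,RuST}. Lemma~\ref{L:small-surf} applies the rank-based method of Bodlaender, Cygan, Kratsch and Nederlof~\cite{BCKN}.

\section{Preliminaries}\label{S:prelim}

\subsection{2-complexes}

We follow the terminology of~\cite{CMM}. The simplices of $\C$ are \emph{nodes}, \emph{segments} and \emph{triangles}, and a segment in no triangle is \emph{isolated}. If three triangles share a segment (a \emph{3-book}), then every graph embeds into $\C$~\cite[Proposition~3.1]{CMM}. Suppose there is no 3-book. Then the link of each node is a disjoint union of cycles, paths and points, called its \emph{cones}, \emph{corners} and isolated segments. A node is \emph{singular} unless its link is a single cone or a single corner.

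Remove the isolated segments and split every singular node into one copy per cone or corner. This gives the \emph{detached surface}, possibly disconnected and with boundary, whose total Euler genus is at most $c$. We write $\C^\circ$ for the set of points of $\C$ that have a neighborhood homeomorphic to the plane. As usual, and without loss of generality, embeddings are piecewise linear and avoid the boundary of the detached surface, except at singular nodes.

A graph that embeds into $\C$ has Euler genus at most $5c$. Indeed, subdivide it at the singular nodes and split it there, once for each component of the link. The result has Euler genus at most $c$. At most $2c$ identifications of vertices restore the graph, and each adds at most two to the Euler genus.

A \emph{$c$-host} is a 2-complex with at most $c$ simplices, at least one triangle, and no 3-book. Planar components of a graph do not affect its embeddability into a $c$-host, since they fit into a small unused disk.

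\subsection{Graphs on surfaces}

We refer to~\cite{MT} for the following facts. Cellular embeddings are described by \emph{signed rotation systems}. Euler genus is minor-monotone and additive over blocks and components. A simple graph of Euler genus at most $g$ with $v$ vertices has at most $3(v+g)$ edges, and at most $2(v+g)$ if it is bipartite. Planarity can be tested, and a plane drawing found, in linear time.

We also use the \emph{tree--cotree decomposition}~\cite{Epp03}. Let $B$ be a spanning tree of a graph cellularly embedded with Euler genus $g$. In linear time, the other edges can be split into a set dual to a spanning tree of the dual graph and a set $X$ of $g$ edges. The graph $B\cup X$ has a single face, which is a disk.

A planar graph with no $k\times k$ grid minor has treewidth less than $6k$~\cite{RST}. A \emph{bramble} is a family of connected subgraphs, any two of which meet or are adjacent; its \emph{order} is the least size of a vertex set meeting them all. The largest order of a bramble is the treewidth plus one~\cite{ST}. A tree decomposition, and hence a branch decomposition, of width $O(w)$ of a graph of treewidth $w$ can be found in time $2^{O(w)}n$~\cite{Kor}.

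The \emph{layers} $L_1,L_2,\dots$ of a plane graph are defined by peeling: $L_i$ is the set of vertices on the outer face once $L_1,\dots,L_{i-1}$ are deleted. Equivalently, $v\in L_i$ if $i$ is the least number of vertices, including $v$, on a curve from $v$ to the outer face that meets the graph only at vertices. We will use the following observation twice.
\begin{itemize}
\item[($*$)] Let $d\ge2$, and let $U$ be a component of the graph induced by $L_d\cup L_{d+1}\cup\cdots$. Then all neighbors of $U$ lie in a connected subgraph with vertices in $L_{d-1}$.
\end{itemize}
Indeed, $U$ lies in a bounded face of the graph induced by $L_{d-1}$. The boundary of that face is connected, because this graph has all its vertices on its outer face.

\begin{lemma}\label{L:grid}
Consider a $k\times k$ grid minor of a plane graph, where $k\ge10$, and let $k'=\lfloor k/10\rfloor$. Some $k'\times k'$ subgrid has branch sets that avoid the first $k'$ layers.
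\end{lemma}
\begin{proof}
Deletions and contractions do not increase layer numbers, so we may assume that the graph is the grid. It is a subdivision of a 3-connected graph, so its faces are the unit squares and the perimeter. Consider the two subgrids with both coordinates in $[k'+1,2k']$, or both in $[k-2k'+1,k-k']$. One of them is at $\ell_\infty$-distance at least $k'$ from the perimeter and from the outer face. A curve from this subgrid to the outer face, meeting the grid only at vertices, meets more than $k'$ of them.
\end{proof}

\subsection{Sketches}

Let $\Delta=600$. A \emph{sketch} is a graph, possibly with loops and multiple edges, with the following data.
\begin{itemize}
\item Each edge is \emph{fat} or \emph{thin}, and each vertex is \emph{rigid} or \emph{free}.
\item A rigid vertex has degree at most $\Delta$, all its edges are fat, and it has a \emph{rotation}, that is, a cyclic order of its half-edges.
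\item An edge with two rigid ends has a \emph{sign}.
\end{itemize}
A \emph{drawing} of a sketch in $\C$ is an embedding of its graph with two properties. First, the rigid vertices and the relative interiors of the fat edges lie in $\C^\circ$. Second, local orientations can be chosen at the rigid vertices so that the rotations are as prescribed, and so that an edge with two rigid ends is positive exactly when it carries one local orientation to the other. A graph is a sketch with thin edges and free vertices. A signed rotation system \emph{of a sketch} must extend the prescribed rotations and signs.

Isomorphisms of sketches preserve all these data. They reduce to graph isomorphisms with polynomial overhead, so isomorphism of sketches of size $m$ can be tested in time $2^{O(m)}$~\cite{Babai}.

\section{Reduction to a graph with few flat parts}\label{S:flat}

A \emph{flat set} of $G$ is a vertex set $Z$, together with a plane drawing of $G[Z]$ in which every vertex with a neighbor outside $Z$ is on the outer face. The layers of $Z$ are those of this drawing. A \emph{$g$-flat system} consists of disjoint flat sets $Z_1,\dots,Z_m$, with $m=O(g)$, that have the following property. For all positive integers $d_1,\dots,d_m$, deleting from each $Z_j$ all but its first $d_j$ layers leaves a graph of treewidth $O(g+\sum_jd_j)$. The implied constants are absolute. This section proves the following.

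\begin{proposition}\label{P:flat}
Let $G$ be a connected simple graph of size $n$, let $M$ be a possibly empty matching in $G$, and let $H$ be the simple graph underlying $G/M$. Given a cellular embedding of $H$ of Euler genus at most $g$, one can, in time $2^{O(g)}n$, compute a $g$-flat system of $G$ or correctly report that $G$ has Euler genus larger than $g$.
\end{proposition}

\subsection{Cutting along shortest paths}

Let $\pi\colon V(G)\to V(H)$ be the contraction map; we may assume that $H$ has an edge. Put a new vertex in each face of $H$ and join it to all corners of that face. This gives a triangulation $\Theta$. Let $B$ be a breadth-first search tree of $\Theta$ from a vertex $\rho$ of $H$, and let the \emph{height} $h(v)$ be the distance from $\rho$ to $v$ in $\Theta$. The tree--cotree decomposition gives a set $X$ of at most $g$ edges and a tree $\tau$, of maximum degree three, whose nodes are the triangles of $\Theta$.

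For $S\subseteq V(\tau)$, let $K(S)$ consist of $\rho$, the edges of $X$, the sides of the triangles in $S$, and the paths of $B$ from the ends of all these edges to $\rho$. It is connected, and its faces are disks, since the only face of $K(\emptyset)$ is a disk.

Let $\tau_v$ be the set of triangles incident to $v$ or to a descendant of $v$ in $B$. Suppose that $v\notin K(\emptyset)$. A walk around the subtree of $v$ crosses only edges dual to edges of $\tau$, so $\tau_v$ is a subtree of $\tau$. Moreover, $v\in K(S)$ if and only if $\tau_v$ meets $S$. For a connected subgraph $J$ of $G$ that avoids $\pi^{-1}(K(\emptyset))$, the union $\tau_J$ of the sets $\tau_{\pi(x)}$, for $x\in V(J)$, is therefore a subtree. If $\tau_J$ and $\tau_{J'}$ are disjoint, then so are $J$ and $J'$.

Root $\tau$, and call a set of nodes \emph{closed} if it is closed under lowest common ancestors. Every set has a closed superset at most twice as large. If $S$ is closed, each component of $\tau-S$ has at most two neighbors in $S$. When it has two, one is the nearest proper ancestor in $S$ of the other.

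\begin{lemma}\label{L:hit}
In time $2^{O(g)}n$, one can find a set $S$ of at most $2g$ triangles such that $G-\pi^{-1}(K(S))$ is planar, or correctly report that $G$ has Euler genus larger than $g$.
\end{lemma}
\begin{proof}
For a subtree $\sigma$ of $\tau$, let $G_\sigma$ be induced by the vertices $x$ with $\pi(x)\notin K(\emptyset)$ and $\tau_{\pi(x)}\subseteq\sigma$. Its size is $O(|\sigma|)$, because every vertex and edge of its image in $H$ lies on a triangle of $\sigma$. Say that $S$ \emph{hits} $\sigma$ if it meets $\tau_J$ for every Kuratowski subgraph $J$ of $G_\sigma$. With constant-time ancestor queries in $B$ and a planarity test, this can be checked in time $O((|S|+1)|\sigma|)$.

Suppose that $G$ has Euler genus at most $g$, so that it has no $g+1$ disjoint Kuratowski subgraphs. We claim that \emph{a closed set $S$ hitting $\sigma$ has a subset of size at most $2g$ hitting $\sigma$}. Join each node of $S$ to its nearest proper ancestor in $S$, obtaining a tree. The sets $\tau_J\cap S$ are subtrees of it. Hence the least number $\nu$ of nodes that meet them all equals the largest number of pairwise disjoint ones. Choose $\nu$ subgraphs $J$ for which these sets are disjoint. Two of their trees $\tau_J$ can meet only in a component of $\tau-S$, and then each contains one of the two neighbors of that component. The intersection graph of these $\nu$ trees is thus a minor of the tree on $S$, so it is a forest. At least $\nu/2$ of the subgraphs are therefore disjoint, and $\nu\le2g$.

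We compute a small set hitting $\sigma$ recursively, starting from $\sigma=\tau$. If $G_\sigma$ is planar, return the empty set. Otherwise remove a centroid from $\sigma$ and recurse on the at most three components. The centroid and the returned sets together hit $\sigma$. Take a closed superset of size $O(g)$, try all its subsets of size at most $2g$, and return one that hits $\sigma$.

If there is no such subset, the Euler genus exceeds $g$. The same holds if more than $g$ graphs $G_\sigma$ at one depth of the recursion are non-planar, since these graphs are disjoint. In either case we stop. The subtrees at depth $i$ have size $O(n/2^i)$, so the total time is $2^{O(g)}n$.
\end{proof}

Add to $S$ the triangles incident to edges of $X$ and one arbitrary triangle, and replace it with a closed superset of size $O(g)$. Put $K=K(S)$. This graph has $O(g)$ vertices at each height.

Let $D_1,\dots,D_m$ be the faces of $K$ other than the triangles of $S$. They correspond to the components of $\tau-S$. Indeed, an edge outside $K$ is either dual to an edge of $\tau-S$, or joins some $v\notin K$ to its parent in $B$; in the second case its two triangles lie in the subtree $\tau_v$, which avoids $S$. So $m=O(g)$, and the boundary walk of $D_j$ uses edges outside $B$ at most twice. Between these edges it follows $B$ and can turn back only at $\rho$, so its height first decreases and then increases. Consequently:
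\begin{itemize}
\item[($**$)] The boundary walk of $D_j$ visits each height at most four times. Its part below any given height forms at most two arcs, and so does its part above any given height.
\end{itemize}

Let $H_j$ be the plane graph induced by the vertices of $H$ in the open disk $D_j$. Let $Z_j$ be the preimage under $\pi$ of the vertices beyond the first layer of $H_j$. These are the vertices of $H_j$ that share no face of $H$ with a vertex of $K$, so all the sets $Z_j$ can be found in linear time.

Each $Z_j$ is flat. To see this, let $U$ be a component of $H_j$ minus its first layer. All its neighbors in $H$ belong to $H_j$, so by ($*$) they lie in a connected subgraph $O$ of the first layer. The graph $G[\pi^{-1}(U\cup O)]$ is planar by Lemma~\ref{L:hit}. Contracting $\pi^{-1}(O)$ to a vertex shows that $\pi^{-1}(U)$ is flat. We compute the drawing of $G[Z_j]$ by a planarity test, after adding one vertex adjacent to all vertices with a neighbor outside $Z_j$.

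\subsection{Bounding the treewidth}

Fix $d_1,\dots,d_m$. Let $R\subseteq V(G)$ be the set of vertices that are not deleted, and put $R'=\pi(R)$. A tree decomposition of $H[R']$ gives one of $G[R]$ with bags at most twice as large, so we study $H[R']$.

\begin{lemma}\label{L:rooted}
There is an absolute integer constant $\alpha$ such that every minor of $H_j$ whose branch sets all meet $R'$ has treewidth at most $\alpha d_j$.
\end{lemma}
\begin{proof}
It suffices to bound the side $k$ of a grid minor of $H_j$ whose branch sets all meet $R'$. Assume $k\ge100$. By Lemma~\ref{L:grid}, a subgrid of side $\lfloor k/10\rfloor$ avoids the first layer of $H_j$. It lifts to a grid minor of $G[Z_j]$ whose branch sets all meet $R$. By Lemma~\ref{L:grid} again, one of these branch sets avoids the first $\lfloor k/100\rfloor$ layers of $Z_j$. Hence $\lfloor k/100\rfloor<d_j$.
\end{proof}

\begin{lemma}\label{L:sweep}
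For every height $t$ there is a set $X_t$ of $O(g+\sum_jd_j)$ vertices of $H[R']$ that contains those in $K$ at height $t$, and separates those in $K$ below $t$ from those in $K$ above $t$.
\end{lemma}
\begin{proof}
Put $\ell_j=4(\alpha d_j+2)$. Call a point of the boundary of $D_j$ \emph{low} if its height is less than $t-\ell_j$, and \emph{high} if it is more than $t+\ell_j$. Put into $X_t$ the vertices of $H$ in $K$ at height $t$ and, for each $j$, those on the boundary of $D_j$ that are neither low nor high. By ($**$), these are few enough.

Any remaining path from the part of $K$ below $t$ to the part above $t$ has a subpath through some $H_j$ from a low vertex to a high vertex. By Menger's theorem, it suffices to show that only $O(d_j)$ such paths can have pairwise disjoint interiors in $H_j[R']$.

Suppose there are $4p$ of them, with $p\ge2$. View $D_j$ as a closed disk by cutting along $K$. By ($**$), some $p$ of the paths join the same low arc to the same high arc. Call them $Q_1,\dots,Q_p$, from left to right, and let $\Omega$ be the region between $Q_1$ and $Q_p$.

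Extend $h$ linearly over each triangle. Let $y$ be a multiple of four with $|y-t|\le\ell_j-3$; there are at least $\ell_j/4$ choices. The level set $h=y+\frac12$ separates the low side of $\Omega$ from its high side, so it contains an arc across $\Omega$ from $Q_1$ to $Q_p$. Each face of $H$ traversed by this arc has all its heights in $[y-1,y+2]$. It therefore lies in $\Omega$ and avoids the low and high sides. The boundaries of these faces form a connected subgraph $B_y$ of $H_j$ that meets the interior of every $Q_i$. The subgraphs $B_y$ are pairwise disjoint.

Within each $B_y$, contract every vertex that is on no $Q_i$ into a vertex that is on some $Q_i$. Then delete all remaining vertices outside the interiors of the paths. Every branch set of this minor of $H_j$ meets $R'$. The unions of one $B_y$ with the interior of one $Q_i$ give a bramble of order at least $\min(p,\ell_j/4)$ in it. By Lemma~\ref{L:rooted}, $p\le\alpha d_j+1$.
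\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:flat}]
It remains to bound the order of a bramble of $H[R']$. We may assume that this order exceeds $2\max_t|X_t|$. If a set $W$ is smaller than the order, the members of the bramble that avoid $W$ all lie in one component $\beta(W)$ of $H[R']-W$.

Take the largest height $t$ of $\Theta$ such that $\beta(X_t)$ has no vertex of $K$ at height at most $t$; the value $t=0$ has this property. If $t$ is the maximum height, put $W=X_t$. Otherwise $\beta(X_{t+1})$ has a vertex of $K$ at height at most $t$, hence none above $t$, and we put $W=X_t\cup X_{t+1}$. In both cases $\beta(W)$ avoids $K$, so it lies in some $H_j[R']$. By Lemma~\ref{L:rooted}, the order of the bramble is at most $|W|+\alpha d_j+1$.
\end{proof}

\section{Reduction to sketches of width $O(c)$}\label{S:width}

A \emph{decomposition} of a sketch is a rooted binary tree whose leaves correspond to the parts of a partition of the edges into sets of size at most three. Each node determines the set $A$ of edges below it. Its \emph{boundary} $\partial A$ is the set of vertices incident both to $A$ and to its complement. We require every rigid vertex in a boundary to have degree two. The \emph{width} is the largest size of a boundary.

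\begin{proposition}\label{P:width}
Let $G$ be a simple graph of size $n$ with at most $5c$ components, all non-planar, given with a $5c$-flat system. In time $2^{O(c)}n$ one can compute $2^{O(c)}$ sketches of size $O(n)$, each with a decomposition of width $O(c)$, such that for every $c$-host $\C$, the graph $G$ embeds into $\C$ if and only if one of the sketches has a drawing in $\C$. Each sketch has at most $5c$ components, each containing a free vertex.
\end{proposition}

\begin{proof}
\emph{Construction.} We build one sketch for each choice of positive even integers $d_1,\dots,d_m$ with $\sum_j(d_j/2-1)\le2c$. There are at most $2^{m+2c}$ choices.

In the drawing of $G[Z_j]$, delete the layers before the $d_j$-th and consider the boundary of the outer face. Each of its components is a cactus: its blocks are edges and cycles. Call these cycles \emph{rims}. Let $G^*$ be $G$ minus all vertices and edges drawn strictly inside rims. The deleted vertices are those beyond layer $d_j$ of $Z_j$, so $G^*$ has treewidth $O(c)$.

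Orient each rim $C$. For each vertex $u$ of $C$, create a vertex $u_C$. Replace each directed edge $e=uv$ of $C$ with a vertex $z_e$ adjacent to $u_C$, $u$ and $v_C$, in this cyclic order. The new vertices are rigid, the new edges are fat, and all signs are positive. The old vertices are free and the remaining old edges are thin. This is the sketch $Y_0$. In any drawing, the new vertices of $C$ form a two-sided cycle $C'$, and all the \emph{spokes} $z_eu$ leave it on the same side.

\emph{Width.} Compute a branch decomposition of $G^*$ of width $w=O(c)$, and replace each rim edge $e$ with the three edges at $z_e$. A boundary gains the vertices $u_C$ for which the two edges of $C$ at $u$ are separated. Such a vertex $u$ is in the old boundary. Suppose that $r$ rims contribute $i>0$ vertices in total. Each contributes at least two, so $i\ge2r$. The incidence graph between rims and vertices is a forest, so $i\le w+r$. Thus $i\le2w$, and the width is at most $3w$.

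\emph{From a drawing of $Y_0$ to an embedding of $G$.} Take a thin neighborhood of $C'$ and its spokes, pinched at the free ends of the spokes. It is an annulus, and the vertices of $C$ lie in order on one of its boundary circles. Draw $C$ as that circle. The part of $G$ inside $C$ is drawn in a disk bounded by $C$; removing a small disk from one of its faces lets us copy it into the annulus. Doing so for every rim embeds $G$.

\emph{From an embedding of $G$ to a drawing of some $Y_0$.} For even $d$, consider the subgraph of $G$ induced by layers $d-1$ and $d$ of $Z_j$. Call $(j,d)$ \emph{dirty} if some component of this subgraph contains a cycle, and either meets a singular node or has a regular neighborhood of positive genus. (A connected graph with a cycle that avoids the singular nodes lies in $\C^\circ$.) These subgraphs are pairwise disjoint. There are at most $c$ singular nodes and the detached surface has Euler genus at most $c$, so at most $2c$ pairs are dirty. Let $d_j$ be the least positive even integer such that $(j,d_j)$ is not dirty. This is one of our choices.

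Say that a rim has an \emph{empty side} in an embedding of $G^*$ if it lies in $\C^\circ$, is two-sided, and no edge leaves it on one of its sides. If every rim has an empty side, we get a drawing of $Y_0$ by drawing each $C'$ parallel to $C$ on that side. So we restrict the embedding to $G^*$ and adjust it to have this property.

Let $W$ be one of the cacti in $Z_j$ that contains a rim. By ($*$), its other neighbors in $G^*$ lie in a connected subgraph $O$ of layer $d_j-1$. There is such a neighbor, because $G$ has no planar component. Let $W'$ be the smallest connected union of blocks of $W$ that contains all vertices with a neighbor in $O$, or the unique such vertex if there is only one. The rest of $W$ consists of cacti that hang from single vertices of $W'$ and have no other neighbors. Remove them for now.

Let $C$ be a rim in $W'$. By minimality, each component of $W'-V(C)$ has a neighbor in $O$. So every edge leaving $C$ goes to one connected subgraph disjoint from $C$, namely the union of $O$ and $W'-V(C)$. Since $(j,d_j)$ is not dirty, this subgraph, $C$, and the edges between them lie in a subsurface of genus zero in $\C^\circ$. By the Jordan curve theorem, $C$ has an empty side.

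Rims are edge-disjoint, so at each vertex of $W'$ their chosen empty sides occupy at most half of the angles. In another angle, redraw the hanging cacti of that vertex inside a small disk, with each of their rims bounding a face. Now every rim has an empty side.
\end{proof}

\section{Reduction to sketches of size $O(c)$}\label{S:size}

\begin{proposition}\label{P:size}
Let $Y_0$ be a sketch of size $n$ with at most $5c$ components, each containing an edge and a free vertex, given with a decomposition of width $O(c)$. In time $2^{O(c)}n$ one can compute $2^{O(c)}$ sketches of size $O(c)$ such that for every $c$-host $\C$, the sketch $Y_0$ has a drawing in $\C$ if and only if one of them does.
\end{proposition}

\subsection{Five moves}

Choose a free \emph{root} in each component of $Y_0$, and let $T$ be a depth-first search forest from these roots. It is \emph{normal}: the two ends of every edge are comparable in the ancestor order. Every edge is marked as a \emph{tree edge} or a \emph{non-tree edge}.

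Let $A$ be the edge set of a node of the decomposition. Its \emph{terminals} are the vertices of $\partial A$ and the roots incident to $A$. There are $O(c)$ of them, and a rigid terminal has exactly one edge in $A$. All other vertices incident to $A$ are \emph{inner}.

A \emph{run} is a maximal walk along one side of fat edges that passes only through inner rigid vertices, and turns there as in the face-tracing procedure. It is either closed, or each of its ends is a free vertex or a terminal. A \emph{sketch for $A$} is any sketch obtained from $Y_0[A]$ by the following moves.
\begin{enumerate}
\item Make a thin edge fat.
\item Make rigid an inner free vertex of degree at most $\Delta$ whose edges are all fat. Choose its rotation, and the new signs, arbitrarily.
\item Dissolve an inner vertex of degree two, if it is rigid or if both its edges are thin. In the first case the new edge is fat, and its sign, if it needs one, is the product of the old signs. In the second case it is thin. It is a tree edge if and only if both old edges were.
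\item Delete an inner rigid vertex of degree one whose neighbor has another fat edge.
\item Delete a fat non-tree edge $e$, in one of the following cases:
\begin{enumerate}
\item $e$ is a loop at a free vertex that has another fat edge;
\item $e$ has two free ends and is parallel to another fat edge;
\item $e$ occurs exactly once on a closed run;
\item $e$ is the first edge of a run of length at least two from a free vertex back to the same vertex, and occurs only once on it.
\end{enumerate}
\end{enumerate}

Let $Y$ be a sketch for $A$. The moves preserve the following property: in the union of $Y$ with the edges of $Y_0$ outside $A$, the tree edges form a normal spanning forest with the same roots and the same ancestor order. Indeed, we delete only non-tree edges and non-root leaves. A dissolved vertex has a parent edge, and its other edge either leads to its only child, or is a non-tree edge leading to an ancestor. In particular, each component of $Y$ contains a terminal. Also, each edge of $Y$ stands for a path of $Y_0$ with at most one non-tree edge.

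\begin{lemma}\label{L:sound}
Let a move turn $Y$ into $Y'$, and let $Y''$ be any sketch attached to them at terminals only. If $Y'\cup Y''$ has a drawing in $\C$, then so does $Y\cup Y''$. For moves 3, 4 and 5, the converse also holds.
\end{lemma}
\begin{proof}
Moves 1 and 2 only add constraints. For move 3, put the vertex back inside the new edge; if it is rigid, one of its two local orientations gives the prescribed signs. A fat edge has room on both sides along its whole length. So for moves 4, 5(a) and 5(b), we can draw the missing edge next to the other fat edge, in the prescribed angle if its end is rigid. For 5(c) and 5(d), the rest of the run is unaffected by the deletion, and we draw $e$ parallel to it. (If the run is $e$ alone, we draw a small loop.) This restores the rotations at the rigid ends of $e$, and its sign if it has one. For the converse, restrict the drawing.
\end{proof}

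\subsection{Every drawable sketch can be made small}

\begin{lemma}\label{L:shrink}
There is a bound $N=O(c)$ with the following property. Let $Y$ be a sketch for $A$, let $Y''$ be attached to it at terminals only, and suppose that $Y\cup Y''$ has a drawing in a $c$-host $\C$. Then moves turn $Y$ into a sketch $Y'$ with at most $N$ edges such that $Y'\cup Y''$ has a drawing in $\C$.
\end{lemma}
\begin{proof}
Fix the drawing and apply moves as long as possible, using moves 1 and 2 only in agreement with the drawing. Each move decreases the sum of the numbers of edges, thin edges and free vertices, so the process stops. We bound the size of the resulting sketch $Y'$.

There are $O(c)$ thin edges. Indeed, at most $c$ of them pass through a singular node, and the others lie in isolated segments. Of the latter, at most $2c$ reach an end of their segment. Each of the rest is incident to a terminal of degree at most two, because move 3 does not apply and every component has a terminal.

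Let $F$ be the graph of the fat edges, with each vertex at a singular node split according to the cones and corners. It is drawn on the detached surface. Let $e_F$ be its number of edges. Call a vertex of $F$ \emph{loose} if it is free, is a terminal, or has degree one, and let $b$ be the number of loose vertices. Every other vertex is inner and rigid, and has degree at least three.

An inner free vertex of $Y'$ lies at a singular node, has a thin edge, or has degree larger than $\Delta$. An inner rigid vertex of degree one is attached to a vertex with no other fat edge, which is a terminal or has a thin edge. Therefore
\begin{equation}\label{E:loose}
b\le O(c)+2e_F/\Delta .
\end{equation}

Consider the facial walks of the rotation system of $F$; we call them faces. Give weight $\frac12$ to each angle at a loose vertex, and weight $\frac12-\frac1d\ge\frac16$ to each angle at any other vertex of degree $d$. Let $\omega(f)$ be the total weight of the face $f$, and $|f|$ its length. The weights add up to $e_F$ minus the number of non-loose vertices. The Euler genera of the components of $F$ add up to at most $c$. So Euler's formula gives
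\begin{equation}\label{E:euler}
\sum_f(\omega(f)-1)\le b+c .
\end{equation}

Call a face \emph{exceptional} if it contains a vertex of degree one, a loop of $Y'$ at a free vertex, or the edge from a free vertex to its parent. By move 5(a), a free vertex has at most one fat loop, so at most $5b$ faces are exceptional. Every face satisfies $\omega(f)-1\ge|f|/6-1$. We claim that every non-exceptional face satisfies $\omega(f)-1\ge|f|/48$. Let $q$ be its number of angles at loose vertices; these vertices are free.

\emph{Case $q=0$.} The face is a closed run. If all its edges occurred twice on it, it would cover a whole component of $Y'$, and this component would have no terminal. So the edges that occur once form a non-empty subgraph with even degrees, which contains a non-tree edge. Move 5(c) applies, a contradiction.

\emph{Case $q=1$.} The face is a run from a free vertex $u$ to itself. Its first and last edges are distinct and each occurs once. By move 5(d), both are tree edges. Neither is the parent edge of $u$, so they lead to distinct children $x$ and $x'$ of $u$. By normality, $x$ and $x'$ are not adjacent, so $|f|\ge4$.

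If $|f|\ge5$, then $\omega(f)-1\ge(|f|-4)/6\ge|f|/30$. If $|f|=4$, the fourth vertex $a$ is inner, rigid, and adjacent to both $x$ and $x'$. By normality it is a proper ancestor of $u$. It then has a parent edge, a child edge, and the two non-tree edges $ax$ and $ax'$, so its degree is at least four. Hence
\[
\omega(f)-1\ge\tfrac12+\tfrac16+\tfrac16+\tfrac14-1=\tfrac1{12}=|f|/48 .
\]

\emph{Case $q=2$.} If $|f|=2$, the face consists of two parallel fat edges with free ends. One is a non-tree edge, and move 5(b) applies. So $|f|\ge3$, and $\omega(f)-1\ge(|f|-2)/6\ge|f|/18$.

\emph{Case $q\ge3$.} Here $\omega(f)-1\ge|f|/6+q/3-1\ge|f|/6$.

This proves the claim. Now \eqref{E:euler} gives $2e_F/48\le6b+c$, that is, $e_F\le144b+24c$. By \eqref{E:loose} and $\Delta=600$, we get $e_F\le O(c)+0.48\,e_F$. Thus $e_F=O(c)$.
\end{proof}

\subsection{There are few small sketches}

From now on, isomorphisms between sketches for $A$ must fix each terminal and preserve the marking of tree edges. We may assume that $N\ge3$.

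\begin{lemma}\label{L:count}
If $Y_0$ has Euler genus at most $5c$, there are $2^{O(c)}$ pairwise non-isomorphic sketches for $A$ with at most $2N$ edges.
\end{lemma}
\begin{proof}
Add edges between the roots to turn $T$ into a spanning tree; this does not change the Euler genus. Fix a cellular embedding of the resulting graph with Euler genus at most $5c$. It is used only in this proof. By the tree--cotree decomposition, there is a set $X$ of at most $5c$ edges such that $T\cup X$ has a single face, a disk.

Let $K$ be the union of $X$ and the smallest subtree of $T$ that contains the terminals, the ends of $X$, and some fixed edge of $T$. It still has a single face. It consists of $O(c)$ paths, its \emph{branches}, whose ends include all terminals. Cutting the surface along $K$ gives a polygon with $O(c)$ sides. None of this depends on the sketch.

Let $Y$ be a sketch for $A$ with at most $2N$ edges. Each of its edges stands for a path made of at most two paths of $T$ and at most one non-tree edge. A path of $T$ meets the tree $K\cap T$ in a connected set. So each edge of $Y$ meets $K$ in $O(1)$ subpaths.

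Take the union of $K$ and these paths. Dissolve its vertices of degree two, except for the vertices of $Y$ and the ends of branches. The resulting graph $J$ is connected, since each component of $Y$ has a terminal, and it has $O(c)$ edges. Up to an isomorphism fixing the terminals, $J$ is determined by two pieces of data:
\begin{itemize}
\item the number of vertices of $J$ on each branch of $K$;
\item the planar map obtained by cutting $J$ open along $K$, rooted at a fixed corner of the polygon.
\end{itemize}
The first consists of $O(c)$ non-negative integers with sum $O(c)$. The second is a rooted planar map with $O(c)$ edges. Each has $2^{O(c)}$ possible values, the second by Tutte's enumeration~\cite{Tutte}.

The graph of $Y$ is recovered from $J$ by choosing a subgraph and dissolving some vertices, in one of $2^{O(c)}$ ways. Its marks, signs and rotations can be chosen in $2^{O(c)}$ ways, because rigid vertices have degree at most $\Delta$.
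\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:size}]
We compute a table of sketches for each node, from the leaves up. At a leaf, start with $Y_0[A]$. At any other node, start with all unions of one sketch from the table of each child; these are sketches for $A$ with at most $2N$ edges. Explore everything reachable from the starting sketches by moves, keeping one representative of each isomorphism class. The table consists of the representatives with at most $N$ edges.

If the number of representatives exceeds the bound of Lemma~\ref{L:count}, then $Y_0$ has no drawing in a $c$-host, and we return the empty list. Otherwise each node takes time $2^{O(c)}$, and we return the table at the root.

Each returned sketch is obtained from $Y_0$ by moves. By Lemma~\ref{L:sound}, if it has a drawing in $\C$, then so does $Y_0$. Conversely, suppose that $Y_0$ has a drawing in $\C$. Go through the nodes from the leaves up. At each node, Lemma~\ref{L:shrink} lets us replace the part of the current sketch that corresponds to $A$ with a member of the table, while keeping a drawing of the whole. At the root we obtain a returned sketch with a drawing.
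\end{proof}

\paragraph{Recovering embeddings.}
We store with each representative the move, or the union, that produced it. A returned sketch is then derived from $Y_0$ by $O(n)$ explicit moves. Given a signed rotation system of it, we can undo each move in time $\poly(c)$ as in Lemma~\ref{L:sound}. This only subdivides edges, adds pendant edges, or adds edges along faces. If $Y_0$ comes from Proposition~\ref{P:width}, each cycle $C'$ then bounds a face. We contract its spokes, dissolve the vertices $u_C$, and fill the face with the plane graph inside $C$. In time $\poly(c)\,n$, this gives a signed rotation system of $G$ with the same Euler genus and orientability.

\section{Solving small instances}\label{S:small}

\subsection{General complexes and crossings}

Let $\C_k$ be a sphere with $k$ holes, where each hole is spanned by two isolated segments whose ends alternate along its boundary. It has a triangulation with $O(k)$ simplices. A graph has crossing number at most $k$ if and only if it embeds into $\C_k$~\cite{CMM,CM}.

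\begin{lemma}\label{L:small}
Let $\C$ have at most $c$ simplices and no 3-book, and let $Y$ be a sketch of size $O(c)$. One can decide whether $Y$ has a drawing in $\C$ in time $2^{O(c\log c)}$, and in time $2^{O(c)}$ if $\C=\C_k$.
\end{lemma}
\begin{proof}
Consider a drawing. Together with the singular nodes, the isolated segments and the boundary of the detached surface, it forms a graph of size $O(c)$. Adding $O(c)$ vertices and edges makes all faces disks. After barycentric subdivisions, we get a simplicial complex homeomorphic to $\C$, with $O(c)$ simplices, whose 1-skeleton contains the drawing.

Given such a complex, we list all sketches drawn in its 1-skeleton. For this we choose a subgraph, the vertices of degree two to be dissolved, the fat edges and rigid vertices among those that lie in $\C^\circ$, and local orientations. There are $2^{O(c)}$ choices, and we test each result for isomorphism with $Y$.

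It remains to list the complexes. There are $2^{O(c\log c)}$ 2-complexes with $O(c)$ simplices. We discard those with a 3-book. Homeomorphism between complexes of size $O(c)$ without 3-book or isolated node can be tested in time $2^{O(c\log c)}$~\cite[Lemma~3.2]{CM}, and isolated nodes can simply be counted.

A triangulation of $\C_k$ with $O(c)$ simplices is specified by a planar map with $O(c)$ edges, $k$ marked faces, four marked vertices on each of them, and the lengths of $2k$ paths. These data can be listed in time $2^{O(c)}$. Indeed, a planar map is encoded by the two interleaved parenthesis words of a spanning tree and its cotree.
\end{proof}

\subsection{Surfaces}

\begin{lemma}\label{L:small-surf}
Let $Y$ be a sketch with $m$ edges and no isolated vertex. In time $2^{O(m)}$ one can find a signed rotation system of $Y$ of least Euler genus among the orientable ones, and one among the non-orientable ones, whenever they exist.
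\end{lemma}
\begin{proof}
Try all $2^{O(m)}$ ways of extending the signs to all edges. The signs determine orientability. By Euler's formula, it remains to choose rotations at the free vertices so as to maximize the number of faces.

Give each half-edge $a$ two \emph{flags} $a^+$ and $a^-$, one on each side. Each side of an edge pairs two flags, in a way determined by its sign. An \emph{angle} $(a,b)$, meaning that $b$ follows $a$ at their common vertex, pairs $a^+$ with $b^-$. At rigid vertices only the prescribed angles are allowed. A set of angles that covers every flag exactly once defines a permutation of the half-edges at each vertex. Its faces are the alternating cycles of the two pairings. It is a rotation system exactly when each of these permutations is a single cycle.

We build such sets by tracing the faces one at a time, adding one angle per step. Each new face starts at the first uncovered flag. A \emph{state} records the set of covered flags, the first and current flags of the face being traced, and the number of completed faces. There are $2^{O(m)}$ states, and the possible continuations depend only on the state.

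To enforce the single-cycle condition, choose one half-edge at each vertex. Let $\mathcal U$ be the family of sets of half-edges that contain all the chosen ones. For a set $P$ of angles, define $x_P\in\mathbb F_2^{\mathcal U}$ by $x_P(U)=1$ if and only if no angle of $P$ has exactly one of its half-edges in $U$. Let $Q$ be a continuation of $P$. The sets $U$ with $x_P(U)=x_Q(U)=1$ are the unions of cycles of the permutations that include every cycle through a chosen half-edge. Their number is $2^r$, where $r$ is the number of other cycles. So $x_P\cdot x_Q=1$ if and only if $P\cup Q$ is a rotation system.

For each state, we therefore keep only partial solutions whose vectors form a basis of the span of those found. By linearity, if $Q$ completes a discarded solution to a rotation system, it also completes a kept one, with the same number of faces. A basis has at most $2^{2m}$ members and is found by Gaussian elimination. The total time is $2^{O(m)}$.
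\end{proof}

\section{Proof of Theorems~\ref{T:main}, \ref{T:surf} and~\ref{T:cross}}\label{S:proofs}

Proposition~\ref{P:flat} needs an embedding to start from. We obtain it by recursion.

\begin{proposition}\label{P:genus}
Given a connected graph $G$ of size $n$ and an integer $g\ge1$, one can, in time $2^{O(g)}n$, compute a signed rotation system of $G$ of Euler genus at most $g$, or correctly report that none exists.
\end{proposition}
\begin{proof}
Remove loops and parallel edges, which are easily put back, and let $v$ be the number of vertices. If $G$ is planar, we are done. If it has more than $3(v+g)$ edges, reject. If $v\le10g$, apply Lemma~\ref{L:small-surf}.

Otherwise compute a maximal matching $M$. The unmatched vertices form an independent set. Let $u$ be the number of those with degree at least three. If $G$ has Euler genus at most $g$, the bound for bipartite graphs gives $3u\le2(u+2|M|+g)$. So we reject unless $u\le4|M|+2g$.

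Let $H$ be the simple graph underlying $G/M$. Obtain $H'$ from $H$ by removing the unmatched vertices whose degree in $G$ is at most two: delete those of degree one in $H$, and dissolve the others. Then $H'$ is a connected minor of $G$, and its number of vertices is
\[
|M|+u\le\min(v-|M|,\;5|M|+2g)\le0.9\,v .
\]
Recurse on $H'$, and reject if the recursive call rejects. Otherwise, subdividing edges and adding pendant edges gives a cellular embedding of $H$ of Euler genus at most $g$.

Choose $c=O(g)$, with $c\ge g$, so that every surface of Euler genus at most $g$ is homeomorphic to a $c$-host. Apply Proposition~\ref{P:flat}, rejecting if it reports a larger Euler genus. Then apply Propositions~\ref{P:width} and~\ref{P:size}. We obtain $2^{O(g)}$ sketches of size $O(g)$. The graph $G$ has Euler genus at most $g$ if and only if one of them has a signed rotation system of Euler genus at most $g$. Lemma~\ref{L:small-surf} decides this, and we recover a rotation system of $G$ as at the end of Section~\ref{S:size}.

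Apart from the recursive call, the time is $O(n)+2^{O(g)}v$, and $H'$ has size $O(v)$. The number of vertices decreases geometrically, so the total time is $2^{O(g)}n$.
\end{proof}

\begin{proposition}\label{P:list}
Given a graph $G$ of size $n$ and an integer $c\ge1$, one can compute in time $2^{O(c)}n$ a list of $2^{O(c)}$ sketches of size $O(c)$ such that, for every $c$-host $\C$, the graph $G$ embeds into $\C$ if and only if some sketch of the list has a drawing in $\C$.
\end{proposition}
\begin{proof}
Subdivide the edges twice to make $G$ simple, and delete its planar components. If nothing remains, return the list consisting of the empty sketch. If more than $5c$ components remain, or if Proposition~\ref{P:genus} finds that one has Euler genus larger than $5c$, return the empty list.

Otherwise apply Proposition~\ref{P:flat} to each component, with $M=\emptyset$ and $g=5c$. For each $j$, take the union of the $j$-th flat sets of all components, drawn side by side. This is a $5c$-flat system of $G$, since the treewidth of a graph is the largest treewidth of its components. Now apply Proposition~\ref{P:width}, and then Proposition~\ref{P:size} to each resulting sketch.
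\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $\C$ contains a 3-book, the answer is yes. If it is a $c$-host, apply Proposition~\ref{P:list}, and then Lemma~\ref{L:small} to each sketch. This takes time $2^{O(c)}n+2^{O(c)}\cdot2^{O(c\log c)}$.

Otherwise $\C$ is a graph. Keep at most $c+1$ isolated vertices of $G$, and at most $c+1$ other components that are paths. This does not change the answer: if $c+1$ components of one kind are embedded, one of them lies inside a segment, and there is room for arbitrarily many. Dissolve the vertices of degree two, leaving a loop for each cycle component. In an embedding, every vertex of degree at least three lies at a node of at least the same degree, and every cycle contains a node. So either the graph now has size $O(c)$, and Lemma~\ref{L:small} applies, or the answer is no.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:surf}]
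The surface is homeomorphic to a $c$-host with $c=O(g)$, so we apply Proposition~\ref{P:list}. Write $\gamma$ for the total Euler genus of a signed rotation system. A sketch has a drawing on the orientable surface of Euler genus $g$ if and only if it has an orientable system with $\gamma\le g$. It has a drawing on the non-orientable one if and only if it has a system with $\gamma<g$, or a non-orientable system with $\gamma=g$~\cite{MT}. Lemma~\ref{L:small-surf} decides these conditions in time $2^{O(g)}$. We then recover a system for $G$ as at the end of Section~\ref{S:size}, and put the planar components back inside a face.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cross}]
Apply Proposition~\ref{P:list} with $c=O(k)$, and then Lemma~\ref{L:small} with $\C=\C_k$.
\end{proof}

\section{The additive term}\label{S:barrier}

Exhaustive search decides whether a cubic graph with $k$ edges has a homomorphism to a graph with $k^{1/3}$ vertices in time $2^{O(k\log k)}$. We know of no algorithm with a smaller order of growth in the exponent. The next proposition shows that improving the additive term of Theorem~\ref{T:main} would give one. It is a reduction, not an unconditional lower bound.

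\begin{proposition}\label{P:barrier}
Suppose that \Embed$(O(c),c)$ can be solved in time $2^{o(c\log c)}$. Then, given a cubic graph $J$ with $k$ edges and a simple graph $W$ with at most $k^{1/3}$ vertices, one can decide in time $2^{o(k\log k)}$ whether $J$ has a homomorphism to $W$.
\end{proposition}
\begin{proof}
A \emph{chain} from $u$ to $v$ consists of two disjoint copies of $K_{3,3}$, with chosen edges $xy$ and $x'y'$, and three \emph{links} $ux$, $yx'$ and $y'v$. Let $G$ be $J$ with every edge replaced by a chain.

Guess the number $n_{ab}$ of edges of $J$ mapped to each edge $ab$ of $W$, with $\sum n_{ab}=k$. There are at most $(k+1)^{k^{2/3}}=2^{o(k)}$ guesses. Let $\C$ have one sphere $S_a$ for each vertex $a$ of $W$, and $n_{ab}$ chains from $S_a$ to $S_b$, all attached at distinct nodes. Both $G$ and $\C$ have size $O(k)$. A homomorphism that agrees with the guess gives an embedding, because disjoint stars with prescribed leaves can be drawn in a sphere.

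Conversely, suppose that $G$ embeds into $\C$. A cycle that meets the interior of one link of $\C$ contains all three links of that chain. So each of the $2k$ copies of $K_{3,3}$ in $G$ either contains all three links of some chain of $\C$, or, being non-planar, fills a copy of $K_{3,3}$ in $\C$. A chain of $\C$ used in the first way serves only one copy, and any other chain serves at most two. There are $k$ chains, so every copy in $\C$ is filled.

The vertices of $J$ have degree three, so they must lie in the spheres. Each copy of $K_{3,3}$ in $G$ has two further edges, which leave along the two adjacent links of $\C$. An edge entering a middle link must end on the neighboring copy. Hence each chain of $G$ follows a chain of $\C$, and its ends lie in the two spheres joined by that chain. Mapping each vertex of $J$ to the index of its sphere is a homomorphism to $W$.
\end{proof}

\end{document}
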